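# Arithmeticity of Mapping Class Groups of Manifolds with Finite Fundamental Group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine when the group $\mathcal D(M)$ of pseudoisotopy classes of diffeomorphisms of a closed manifold of dimension $n\ge5$ with finite fundamental group is commensurable to an arithmetic group. For odd $n$ it always is. For even $n$ there is one explicit obstruction. It is nonzero for $(\mathbb RP^3\times S^3)\,\#\,(S^3\times S^3)$, so the arithmeticity theorem announced by Triantafillou in 1994 is false as stated. The same classification holds for $\pi_0(\mathrm{Diff}\,M)$ when $n\ge6$.

---

Let $M$ be a closed connected smooth manifold of dimension $n\ge5$ with finite fundamental group $\pi$, orientation character $w:\pi\to\{\pm1\}$ and universal cover $\tilde M$. We study the group $\pi_0(\mathrm{Diff}\,M)$ of isotopy classes of diffeomorphisms and its quotient $\mathcal D(M)$, the group of pseudoisotopy classes. As in [S], *commensurability* is the equivalence relation generated by homomorphisms with finite kernel and image of finite index.

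Sullivan [S] proved that these groups are commensurable to arithmetic groups when $\pi$ is trivial. The finite kernels are needed, as Krannich and Randal-Williams showed [KR]. Mezher [Mz] removed them for homeomorphisms of smoothable 2-connected manifolds of dimension $\ge6$.

For finite $\pi$ and orientable $M$, Triantafillou [T1, T3] stated that $\mathcal D(M)$ is commensurable to an arithmetic group, and deduced that $\pi_0(\mathrm{Diff}\,M)$ is of finite type. Bustamante, Krannich and Kupers [BKK] found a gap in the argument. They recovered the finite type statement for $n\ge6$, and proved arithmeticity, up to commensurability, for the group of simple self-equivalences. To our knowledge the question for diffeomorphisms has remained open. Goldman [G] recently asked it for nilpotent manifolds.

The answer is expressed in terms of rational homotopy theory. Let $G_M$ be the algebraic group of homotopy classes of $\pi$-equivariant automorphisms of the minimal model of $\tilde M$ which fix the fundamental class and the Pontryagin classes. Take a semisimple Levi subgroup of $G_M$, and let $S$ be the product of its $\mathbb Q$-simple factors **other than those isogenous over $\mathbb Q$ to $SL_2$**.

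For $n=2k$ put $H=H_k(\tilde M;\mathbb R)$, and let $K$ be a maximal compact subgroup of $S(\mathbb R)$. By polar decomposition there is a $K\times\pi$-invariant inner product on $H$ for which the intersection form is $\langle u,v\rangle=(Ju,v)$ with $J$ orthogonal. Consider the condition
$$\operatorname{tr}(gJ\xi\mid H)=0\qquad\text{for all } g\in\pi-\{1\}\text{ and all }\xi\in\operatorname{Lie}K.\tag{$*$}$$
We show:

**Theorem 1.** *If $n\ge5$ is odd, then $\mathcal D(M)$ is commensurable to an arithmetic group. If $n\ge 6$ is even, then this is so if and only if $(*)$ holds. For $n\ge6$ the same statements hold for $\pi_0(\mathrm{Diff}\,M)$.*

Orientability is not assumed. For $n=2k$, call $g\in\pi-\{1\}$ *active* if $w$ is trivial on its centralizer and $w(h)=-(-1)^k$ whenever $hgh^{-1}=g^{-1}$. Let $r$ be the number of active elements up to conjugation and inversion. For odd $n$ put $r=0$.

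**Theorem 2.** *Let $n=2k\ge6$. If $r=0$, then $\mathcal D(M)$ and $\pi_0(\mathrm{Diff}\,M)$ are commensurable to arithmetic groups. If $r>0$, then neither group of $M\,\#\,3(S^k\times S^k)$ is commensurable to an arithmetic group.*

Thus among orientable manifolds every nontrivial $\pi$ gives counterexamples in each dimension $n\equiv2 \pmod 4$, $n\ge6$. In dimensions $n\equiv0\pmod4$, $n\ge8$, there are counterexamples exactly when some element of $\pi$ is not conjugate to its inverse.

**Theorem 3.** *For $M=(\mathbb RP^3\times S^3)\,\#\,(S^3\times S^3)$, neither $\mathcal D(M)$ nor $\pi_0(\mathrm{Diff}\,M)$ is commensurable to any residually finite group. The same is true of a certain nilpotent orientable $6$-manifold with fundamental group $\mathbb Z/2$.*

The second example answers Goldman's question negatively. The one case we do not decide is $\pi_0(\mathrm{Diff}\,M)$ for $n=5$. The only missing input there is the Hatcher–Wagoner exact sequence, which we quote for $n\ge6$.

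## Outline of proofs

There is a homotopy theoretical part and a geometric part. The first shows that certain characteristic classes of fibrations give homomorphisms from mapping class groups onto arithmetic groups. The second supplies two such classes: one from the Pontryagin classes, and one from fixed point theory, which detects the difference between isotopy and pseudoisotopy. Surgery identifies what these classes miss.

**Theorem 4.** *Each of $\mathcal D(M)$, $n\ge5$, and $\pi_0(\mathrm{Diff}\,M)$, $n\ge6$, is commensurable to a group $\Pi$ which maps onto an arithmetic group $\Delta$ with kernel commensurable to $\mathbb Z^r$.*

The kernel comes from $L_{n+2}(\mathbb Z\pi,w)$ and is detected by $\rho$-invariants of mapping tori. Modulo a finite group the extension is central, and it is classified by an equivariant signature cocycle $\mu$.

**Theorem 5.** *For even $n$ the following are equivalent:*

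1. *$\Pi$ is commensurable to an arithmetic group;*
2. *$\mu$ is a coboundary on $\Delta$;*
3. *condition $(*)$ holds.*

*In this case $\Pi$ is commensurable to $\Delta\times\mathbb Z^r$.*

Theorems 4 and 5 give Theorem 1. Theorems 2 and 3 are then computations.

Coefficients are rational unless indicated, and algebraic groups are linear and defined over $\mathbb Q$. We use freely that arithmetic subgroups are finitely generated and virtually torsion free. We also use that they are preserved by surjections of algebraic groups and by intersection with algebraic subgroups [Se].

## The homotopy theoretical part

Orient $\tilde M$. Let $Aut(M)$ be the monoid of based self-equivalences of $M$ which induce the identity on $\pi$ and whose based lifts preserve the orientation. Let $\mathrm{Diff}_*$ be the group of diffeomorphisms in $Aut(M)$. Put $\Gamma=\pi_0\mathrm{Diff}_*$, and let $\Lambda$ be its image in $\pi_0Aut(M)$.

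Let $B_0=B\mathrm{Diff}_*$, and let $B$ be the classifying space of the components of $Aut(M)$ lying in $\Lambda$. With $P=\pi_2(B,B_0)$ we have an exact sequence
$$\pi_2B\to P\xrightarrow{\ \partial\ }\Gamma\to\Lambda\to1 .$$
An element of $P$ is represented by a diffeomorphism $f$ with a homotopy from the identity to $f$. Base points can be ignored in this description. We write $T_f$ for the mapping torus.

Let $C(M)$ be the group of diffeomorphisms $F$ of $M\times I$ which fix $M\times0$ pointwise. Taking $F|M\times1$ with the homotopy $\mathrm{pr}_M\circ F$ defines a $\Gamma$-equivariant homomorphism $p:\pi_0C(M)\to P$ with normal image. Put
$$\bar P=P/\operatorname{im}p,\qquad \bar\Gamma=\Gamma/\partial(\operatorname{im}p).$$
Since $\pi$ is finite, $\Gamma$ is commensurable to $\pi_0(\mathrm{Diff}\,M)$ and $\bar\Gamma$ to $\mathcal D(M)$.

Let $X$ be the Postnikov section of $M$ through degree $n+2$. The monoids of self-equivalences of $M$ and $X$ have the same $\pi_0$ and $\pi_1$. Let $X_{\mathbb Q}$ be the fibrewise rationalization of $X$ over $B\pi$, and $\mathcal M$ the equivariant minimal model of $\tilde X$. We use the following theorem of Triantafillou [T2, Theorems 6 and 11], which is unaffected by the gap mentioned above; see also [BKK, Proposition 2.1].

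*The group $\mathrm{Aut}_\pi(\mathcal M)$ is algebraic. The automorphisms equivariantly homotopic to the identity form a unipotent normal subgroup $\mathcal N$. The rational points of $A=\mathrm{Aut}_\pi(\mathcal M)/\mathcal N$ are the homotopy classes of based self-equivalences of $X_{\mathbb Q}$ inducing the identity on $\pi$. The map $a:\pi_0Aut(M)\to A(\mathbb Q)$ has finite kernel and arithmetic image.*

The group $G_M$ is the stabilizer in $A$ of the fundamental class and the Pontryagin classes. Let $G\subset G_M$ be the Zariski closure of $a(\Lambda)$, and $G'$ its preimage in $\mathrm{Aut}_\pi(\mathcal M)$. Let $B_{\mathbb Q}$ classify the based self-equivalences of $X_{\mathbb Q}$ whose classes lie in $G(\mathbb Q)$. Rationalization and spatial realization give maps
$$B\longrightarrow B_{\mathbb Q}\longleftarrow BG'(\mathbb Q),$$
where $G'(\mathbb Q)$ is discrete. Induction over the cells of $M$ gives $\pi_2B_{\mathbb Q}=\pi_2B\otimes\mathbb Q$.

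Let $V$ be a finite-dimensional algebraic representation of $G$. Call $c\in H^2(B,B_0;V)$ *algebraic* if its image in $H^2(B;V)$ comes from a class $c_{\mathbb Q}\in H^2(B_{\mathbb Q};V)$ whose pullback to $G'(\mathbb Q)$ is represented by a polynomial cocycle. Direct sums of algebraic classes, and their images under $G$-maps, are algebraic. Evaluation of $c$ on relative spheres is a $\Gamma$-equivariant homomorphism $\theta:P\to V$.

We will recognize algebraic classes as follows. The fibrewise cochains of $\tilde X_{\mathbb Q}$ form an algebra $\mathcal C$ with $\pi$-action in the derived category of local systems on $B_{\mathbb Q}$. Over $B$ it agrees through degree $n+2$ with the fibrewise cochains of $\tilde M$. Over $BG'(\mathbb Q)$ it is $\mathcal M$. Now $\mathrm{Ext}^2$ of rational $G'$-modules is computed by polynomial cochains. Hence a morphism $\mathbb Q\to V[2]$ built from $\mathcal C$ pulls back to a polynomial class whenever the same construction can be carried out with $\mathcal M$ in the derived category of rational $G'$-modules.

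**Proposition 6.** *Suppose that $a(\Lambda)$ is arithmetic in $G$, that $c$ is algebraic, and that $\theta(P)$ is a lattice in $V$. Then there are an extension $E$ of $G$ by a vector group and a homomorphism $\Phi:\Gamma\to E(\mathbb Q)$ over $a$ with the following properties. Its image is arithmetic, and its kernel contains $\partial(\ker\theta)$ with finite index.*

*Proof.* Let $\hat B\to B_{\mathbb Q}$ be the $K(V,1)$-fibration classified by $c_{\mathbb Q}$. Then $\pi_1\hat B$ is an extension of $G(\mathbb Q)$ by
$$\bar V=V/\mathbb Q\,\theta(\pi_2B).$$
The relative class $c$ gives a lift $B_0\to\hat B$, and hence $\Phi:\Gamma\to\pi_1\hat B$. Up to sign, $\Phi\partial$ is $\theta$ followed by $V\to\bar V$. Since $\ker a$ is finite and $\theta(P)$ is a lattice, $\ker\Phi$ is as stated and $\Phi(\Gamma)\cap\bar V$ is a lattice.

The polynomial cocycle defines an algebraic extension $E'$ of $G'$ by $V$, with a surjection $E'(\mathbb Q)\to\pi_1\hat B$. The preimage $\mathcal N'\subset E'$ of $\mathcal N$ is unipotent, and $\mathcal N'(\mathbb Q)$ maps onto $\bar V$. This map factors through the abelianization, on which it is $\mathbb Q$-linear, so it is algebraic. Its kernel is normal in $E'$, because $E'(\mathbb Q)$ is Zariski dense. Let $E$ be the quotient. Rational points are exact for unipotent kernels, so $E(\mathbb Q)=\pi_1\hat B$.

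It remains to compare $\Delta=\Phi(\Gamma)$ with an arithmetic subgroup $\Delta'$ of $E$. After passing to subgroups of finite index, they have the same finitely generated image in $G$. For a suitable integer $m$, the invariant lattice $L=\frac1m(\Delta\cap\bar V)$ contains $\Delta'\cap\bar V$ and the differences between chosen lifts of generators to $\Delta$ and $\Delta'$. Then $L\Delta=L\Delta'$ contains both groups with finite index. ∎

## The geometric part

Consider a real symmetric or skew form on which $\pi$ acts with $\langle hu,hv\rangle=w(h)\langle u,v\rangle$. For $g\in\ker w$ put
$$\operatorname{sign}(g)=\sum_\lambda\lambda\,\mathrm{sig}_\lambda,$$
where $\mathrm{sig}_\lambda$ is the signature of the associated Hermitian form on the $\lambda$-eigenspace of $g$. By the $G$-signature theorem [AS], $\operatorname{sign}(g)=0$ for a closed oriented manifold on which $\langle g\rangle\neq1$ acts freely.

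Write $L_m=L_m^s(\mathbb Z\pi,w)$. By Wall [W2], this group is finitely generated, it is finite for odd $m$, and for even $m$ it is rationally the Witt group of forms over $\mathbb R\pi$. For $m=2j$ the signature therefore identifies $L_m\otimes\mathbb R$ with the space of functions $\sigma$ on $\ker w$ such that
$$\sigma(hgh^{-1})=w(h)\sigma(g),\qquad \sigma(g^{-1})=\overline{\sigma(g)}=(-1)^j\sigma(g).$$
For trivial $w$ this is the classical multisignature. For nontrivial $w$, the polar part $J$ of a form is an isometry onto its twist by $w$. So restriction to $\ker w$ followed by induction is multiplication by $2$. In the other order the composite is $\sigma\mapsto\sigma-\sigma^h$, where $w(h)=-1$. This gives the claim.

Let $s(y)$ be the restriction of the signature of $y\in L_m$ to $\ker w-\{1\}$, with $s=0$ for odd $m$. We record two consequences.

* The group $s(L_{n+2})$ is free abelian of rank $r$.
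* The image of $L_m(\mathbb Z)$ has finite index in $\ker s$. It acts on smooth structure sets through the finite group $bP_m$, so $\ker s$ has finite orbits there.

The next result is essentially contained in [BKK, §2]. We prove it in the form needed.

**Proposition 7.** *The group $a(\Lambda)$ is arithmetic in $G$. Moreover $G$ contains every $\mathbb Q$-simple subgroup of $G_M$ whose real points are noncompact.*

*Proof.* The alternating product of the reduced norms on the $\mathbb Q\pi$-modules $H_i(\tilde M)$ is an algebraic homomorphism $\nu$ from $G_M$ to the torus of central units of $\mathbb Q\pi$. Modulo the norms of $\pm\pi$, it computes the reduced norm of the Whitehead torsion. Let $G^s$ be the preimage of this finite group of norms. Since $SK_1(\mathbb Z\pi)$ is finite [O], the simple equivalences in $a^{-1}(G^s)$ form a subgroup $\Lambda'$ of finite index.

Let $\Lambda'$ act on the simple structure set of $M$. The stabilizer of the identity is $\Lambda$, and we claim that its orbit is finite. The map $[M,G/O]\to\bigoplus H^{4i}(M)$ given by Pontryagin classes is finite-to-one. So the elements of $\Lambda'$ have only finitely many normal invariants.

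Suppose $f_1,f_2\in\Lambda'$ are joined by a normal cobordism with obstruction $y\in L_{n+1}$. Both ends of its $\pi$-cover are $\tilde M$, with the same action and orientation. Gluing them gives a closed oriented manifold with a free action. By Novikov additivity and the $G$-signature theorem, $s(y)=0$. Since $\ker s$ has finite orbits, the claim follows.

Hence $a(\Lambda)$ is arithmetic in $G^s$, and so in $G$. Every semisimple subgroup of $G_M$ lies in $\ker\nu$. The last assertion now follows from Borel's density theorem. ∎

By the $s$-cobordism theorem, $\bar P$ is the simple structure set of $M\times I$ relative to its boundary. So surgery [W1] gives an exact sequence of groups
$$L_{n+2}\to\bar P\to[\Sigma M_+,G/O]\to L_{n+1}.$$

**Proposition 8.** *Let $V_1=\bigoplus_{0<4i\le n}H^{4i-1}(M)$. There is an algebraic class whose evaluation $\theta_1:P\to V_1$ factors through $\bar P$ and has a lattice as image. Its kernel in $\bar P$ contains the image of $L_{n+2}$ with finite index.*

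*Proof.* Let $\mathcal H^*$ be the cohomology of the invariants $\mathcal C^\pi$. For $4i\le n$ consider the triangle
$$\mathcal H^{4i-1}[1]\to(\tau_{[4i-1,4i]}\mathcal C^\pi)[4i]\to\mathcal H^{4i}\to\mathcal H^{4i-1}[2].$$
The Hirzebruch class $\ell_i(M)$ is a section of $\mathcal H^{4i}$ over $B_{\mathbb Q}$. Over $B_0$, the Hirzebruch class of the vertical tangent bundle lifts it to the second term. The obstruction to extending this lift over $B$ lies in $H^2(B,B_0;\mathcal H^{4i-1})$.

Its absolute image is the composite of $\ell_i(M)$ with the last arrow, so the obstruction is algebraic. Its value on an element of $P$ is, up to sign, the $H^{4i-1}(M)\otimes H^1(S^1)$ component of $\ell_i(T_f)$. Here the homotopy identifies $T_f$ with $M\times S^1$. These values define $\theta_1$, and they depend only on the normal invariant.

Products vanish in the cohomology of a suspension, and $\ell(M)$ is invertible. So the change of the total Hirzebruch class gives an isomorphism
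$$[\Sigma M_+,G/O]\otimes\mathbb Q\cong\bigoplus_{i>0}H^{4i-1}(M).$$
The right side is $V_1$, with one further summand $H^n(M)$ if $4\mid n+1$. That summand records the ordinary signature, so it vanishes on $\bar P$.

Conversely, suppose it vanishes on a normal invariant. Gluing the two ends and using the $G$-signature theorem shows that all signatures of the surgery obstruction vanish. The obstruction then has finite order, and a multiple of the normal invariant comes from $\bar P$. The proposition follows from the exact sequence. ∎

## Isotopy and pseudoisotopy

Let $\pi$ act on $\pi-\{1\}$ by conjugation, and put
$$V=\big(H_2(\tilde M)\otimes\mathbb Q[\pi-\{1\}]\big)_\pi=Wh_1^+(\pi;\pi_2M)\otimes\mathbb Q .$$
For $n\ge6$ there is an exact sequence [HW; I, (0.1)]
$$Wh_1^+(\pi;\mathbb Z/2\oplus\pi_2M)\to\pi_0C(M)\to Wh_2(\pi)\to0 .$$
The group $Wh_2(\pi)$ is a quotient of $K_2(\mathbb Z\pi)$, which is finite [Kk]. So the abelian group $\pi_0C(M)$ is finitely generated of rank at most $\dim V$. This is the only use of $n\ge6$ in this section.

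**Proposition 9.** *For $n\ge6$ there is an algebraic class whose evaluation $\theta_2:P\to V_2$ maps $\operatorname{im}p$ with finite kernel onto a lattice in $V_2$.*

The class will express the fact that deck transformations have no fixed points.

Let $(T,T_0)$ be a finite CW pair. Cohomology below has coefficients in a finite-dimensional local system on $T$. Let $O\subset T\times\mathbb R^m$ be open. Let $\varphi:O\to O$ be a map over $T$ with relatively compact image and no fixed points over $T_0$. Dold's transfer [Do]
$$t_\varphi:H^2(O)\to H^2(T,T_0)$$
multiplies by the pullback of the generator of $H^m(\mathbb R^m,\mathbb R^m-0)$ under $z\mapsto z-\varphi(z)$, and then integrates over $\mathbb R^m$. It is natural, it depends only on $\varphi$ near the fixed set, it is invariant under homotopies through such maps, and it satisfies $t_{\alpha\beta}\,\beta^*=t_{\beta\alpha}$.

Now let $Y\to T$ be a Hurewicz fibration whose fibres have finite homotopy type, and let $g:Y\to Y$ be a map over $T$. Let $Y_0\subset Y|T_0$ be a $g$-invariant compact fibrewise ENR on which $g$ has no fixed points. Assume that this inclusion is a closed cofibration and an equivalence on each fibre. For fibrewise ENRs and their mapping cylinders see [CJ].

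A *domination* consists of an open set $O$ as above and maps $i:Y\to O$ and $q:O\to Y$ over $T$ such that:

* $i$ has relatively compact image;
* $q(O|T_0)\subset Y_0$;
* $qi\simeq\mathrm{id}$ over $T$, relative to $Y_0$.

Then $igq$ has no fixed points over $T_0$.

**Lemma 10.** *Dominations exist. For $x\in H^2(Y)$, the class $t_g(x)=t_{igq}(q^*x)\in H^2(T,T_0)$ is independent of the domination. Its image in $H^2(T)$ is the trace of the endomorphism $c\mapsto x\cdot g^*c$ of the fibrewise cochains of $Y$, taken in the derived category over $T$.*

*Proof.* Over an open subset of $T$ we ask that the closure of the image of $i$ be proper over that subset. Dominations exist near $T_0$, by the ENR property. They exist near every other point, by local fibre homotopy triviality.

Two dominations $(O,i,q)$ and $(O',i',q')$ over an open set can be joined by a path in $\mathbb R^m\times\mathbb R^{m'}$, in three steps. Put $\alpha=i'q$.

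1. On $O\times\mathbb R^{m'}$, keep the map $q$ and deform $(i,0)$ linearly to $(i,\alpha i)$.
2. Shrink to the open set of $(z,z')$ for which the segment $[\alpha z,z']$ lies in $O'$. On this set use the homotopies $qz\simeq q'\alpha z\simeq q'z'$.
3. Enlarge to $\mathbb R^m\times O'$, keep $q'$, and deform $(i,\alpha i)$ to $(0,i')$.

A cutoff function now glues the two dominations. The resulting composite $qi$ is a fibre homotopy equivalence which is the identity on $Y_0$. Precomposing $i$ with an inverse relative to $Y_0$ gives a domination. Induction over a finite cover, only one member of which meets $T_0$, proves existence.

For independence take $\alpha=i'gq$ and $\beta=iq'$. Then $\beta\alpha\simeq igq$ and $\alpha\beta\simeq i'gq'$, by homotopies which are stationary over $T_0$. Also $\beta^*q^*x=q'^*x$. Commutativity of the transfer gives the claim.

The last assertion follows from the usual proof of the Lefschetz formula [DP]. Let $\mathcal C_Y$ be the fibrewise cochains of $Y$. Let $\mathcal A$ be the fibrewise compactly supported cochains of $O$, shifted by $m$. The map $(z,y)\mapsto z-i(y)$ gives a Thom class $\omega:\mathbb Q\to\mathcal A\otimes\mathcal C_Y$. Integration gives a pairing $\mathrm{ev}(b\otimes c)=\int b\cdot q^*c$.

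Since $\omega$ is the Thom class of the graph of $i$, contracting it with $\mathrm{ev}$ gives the endomorphism $(qi)^*=\mathrm{id}$ of $\mathcal C_Y$. So the map $\mathcal A\to\mathcal C_Y^\vee$ carries $\omega$ to the coevaluation. The trace of an endomorphism $e$ is therefore $\mathrm{ev}(1\otimes e)\omega$. For $e=x\cdot g^*$ this is the defining formula of $t_{igq}(q^*x)$. ∎

Apply the lemma to the universal fibration with fibre $\tilde M$ over $(B,B_0)$. Take for $g$ the nontrivial deck transformations. Take for $x$ the class with coefficients in $H_2(\tilde M)$ which is tautological on the fibre and vanishes on the base point section. Cohomology with finite-dimensional coefficients is the inverse limit over finite subpairs, so we obtain
$$\kappa=\sum_{g\ne1}t_g(x)\otimes g\ \in H^2(B,B_0;V).$$

The class $\kappa$ is algebraic. Indeed, $\tau_{\le n}\mathcal C=\tau_{\le n+2}\mathcal C$ is dualizable, and $x\cdot g^*$ induces a map $\tau_{\le n}\mathcal C\to\tau_{\le n}\mathcal C\otimes H_2(\tilde M)[2]$. Its trace is defined over $B_{\mathbb Q}$, and likewise for the rational $G'$-module $\mathcal M$. Let $\theta_\kappa:P\to V$ be the evaluation of $\kappa$.

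To compute $\theta_\kappa$, let $\psi:R\to R'$ be a fibre homotopy equivalence of compact fibrewise ENRs over a finite complex $T$. Suppose given a map $R'\to M$, along which we pull back $\tilde M$ and its tautological class $x$. The mapping cylinder, made into a fibration over $T\times I$, defines by the same formula a class
$$\tau(\psi)\in H^2(T\times I,T\times\partial I;V)=H^1(T;V).$$
For $T=S^1$ we regard this as an element of $V$. By naturality, $\tau$ is homotopy invariant and additive under composition. With suitable orientations, $\theta_\kappa$ is $\tau(S^1\times M\to T_f)$. Two further properties will be used.

**(a)** Suppose $R\subset R'$ is a fibrewise strong deformation retract by a homotopy $d_t$. Then $\tilde d_t$ provides a domination of $\tilde R'\times I$. So $\tau(R\subset R')$ is, up to a fixed sign, given by the transfers of the maps $g\tilde d_t$, $g\neq1$. It vanishes if these maps have no fixed points; we then call the deformation *free*. It is unchanged by attaching a cell to $R$, since the fixed sets miss $\tilde R$.

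**(b)** Suppose $\psi$ is a loop of self-equivalences of a fixed space $N$, with $\tilde N$ simply connected. Capping both ends of the cylinder shows that $\tau(\psi)$ is given by the traces of Lemma 10 for the fibration over $S^2$ clutched by $\psi$. Changing $x$ by a class from $S^2$ has no effect, since each $g\ne1$ has Lefschetz number zero.

For $F\in C(M)$ put $\lambda(F)=\tau(S^1\times M\times0\subset T_F)$. Naturality over a wedge of two circles shows that $\lambda:\pi_0C(M)\to V$ is a homomorphism. It is $\Gamma$-equivariant.

**Lemma 11.** *The image of $\lambda$ spans $V$.*

*Proof.* Fix $\alpha\in\pi_2M$ and $g_0\in\pi-\{1\}$. Attach a trivial 2-handle to $M\times I$, obtaining $N\simeq M\vee S^2$. Its upper boundary is $M\,\#\,(S^2\times S^{n-2})$. Let $\iota$ be the sphere $S^2\times\mathrm{pt}$.

Join $\iota$ to a parallel copy by a loop of arcs $\gamma_s$, $s\in S^1$, which represent $g_0$ and sweep out $\alpha$. Join it to an oppositely oriented second copy by a fixed arc representing $g_0$. Since $n\ge5$, general position makes these arcs embedded and disjoint, with interiors missing the spheres. After running through the loop twice, we can frame the arcs periodically. Tubing along them gives a loop of framed embedded spheres
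$$\phi_s=\iota+\gamma_s\iota-\gamma_0\iota .$$
Attach a 3-handle along $\phi_s$. Since $\phi_0\simeq\iota$, the result is a bundle $W\to S^1$ of $s$-cobordisms on $M$. Hence $W=T_F$ for some $F\in C(M)$.

Let $\psi_s$ be a loop of self-equivalences of $N$ which are the identity on $M\times0$ and restrict to $\phi_s$ on $\iota$. Let $R$ be the fibrewise mapping cylinder of $\psi$, with source $R_0$ and target $R_1$. Attach a 3-cell $e$ fibrewise to $R_0$ along $\iota$. Then
$$\lambda(F)=\tau(S^1\times M\subset R\cup e)=\tau(R_0\cup e\subset R\cup e)=\tau(R_0\subset R)=\tau(\psi).$$

For the first equality, both $W$ and $R\cup e$ deform freely onto the family $N\cup_{\phi_s}D^3$. In $W$ the deformation takes place inside the 3-handle. In $R\cup e$ we collapse $N\times I$ onto $\iota\times I\cup N\times1$, moving the $N$-coordinate only slightly. The two copies of $S^1\times M$ in $R$ are fibrewise homotopic. The second equality holds because the pair $(R_0\cup e,S^1\times M)$ is constant over $S^1$. The third is (a). The fourth holds because $R$ deforms freely onto $R_1$.

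The total space $Y$ clutched by $\psi$ is obtained from $(S^2\times M)\vee S^2$ by attaching a 4-cell along
$$[b,\iota]\pm2[\alpha,g_0\iota],$$
where $b$ is the base sphere. It retracts onto $S^2\times M$, and we may take $x$ to be pulled back along this retraction.

The fibrewise cochains of $\tilde Y$ then split into two summands, both preserved by $x$ and $g^*$. The first is the constant complex of $\tilde M$, which contributes nothing in degree 2. The second is constant and concentrated in degree 2, with basis $y_h$ dual to the spheres $h\iota$, $h\in\pi$. Let $u$ generate $H^2(S^2)$. The Whitehead products give
$$x\cdot y_{hg_0}=\pm2\,(h\alpha)\,u\,y_h,\qquad g^*y_h=y_{g^{-1}h}.$$
So $x\cdot g^*$ has a nonzero diagonal entry at $y_h$ only if $g=hg_0^{-1}h^{-1}$, and that entry is $\pm2(h\alpha)u$. By (b),
$$\lambda(F)=\pm2\sum_h h\alpha\otimes hg_0^{-1}h^{-1}=\pm2|\pi|\,(\alpha\otimes g_0^{-1}).$$
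These elements span $V$. ∎

*Proof of Proposition 9.* By Lemma 11 and the rank bound, $\lambda$ is a rational isomorphism. Thus $\theta_\kappa p=j\lambda$ for a linear map $j:V\to V$. This map commutes with $\Gamma$, and hence with $G$.

Let $f=F|M\times1$, let $\varrho$ be the reflection of $I$, and put $\bar F=(f^{-1}\times1)\varrho F\varrho$. Then $p(\bar F)=p(F)^{-1}$.

The inclusion $T_f\subset T_F$ is isomorphic to the inclusion of the bottom of $T_{\varrho F\varrho}$. We have $\varrho F\varrho=(f\times1)\bar F$, and $T_f\times I$ deforms freely onto $T_f$. Naturality over a wedge of two circles therefore gives $\tau(T_f\subset T_F)=\lambda(\bar F)$. By additivity,
$$j\lambda(F)=\lambda(F)-\lambda(\bar F).$$
Since $j\lambda(\bar F)=-j\lambda(F)$, it follows that $j^2=2j$.

Put $V_2=jV$ and use the algebraic class $j\kappa$. Its evaluation satisfies $\theta_2p=2j\lambda$, so $\theta_2(\operatorname{im}p)$ is a lattice in $V_2$. If $j\lambda(F)=0$, then $F$ and $\bar F$ agree modulo torsion, so $p(F)$ has finite order. As $\operatorname{im}p$ is finitely generated abelian, the kernel is finite. ∎

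## The signature cocycle

*Proof of Theorem 4.* For $\mathcal D(M)$, apply Proposition 6 to $\theta_1$. The resulting $\Phi$ factors through $\Pi=\bar\Gamma$. Let $\Theta$ be the kernel of $\theta_1$ in $\bar P$.

For $\pi_0(\mathrm{Diff}\,M)$, take $\Pi=\Gamma$ and $\theta=(\theta_1,\theta_2)$, and let $\Theta=\ker\theta$. The group $P$ is finitely generated. By Propositions 8 and 9, $\theta(P)$ is a lattice, so Proposition 6 applies. Also $\Theta$ maps with finite kernel onto a subgroup of finite index in the kernel of $\theta_1$ on $\bar P$.

In both cases $\Delta=\Phi(\Pi)$ is arithmetic, and $Z=\ker(\Phi:\Pi\to\Delta)$ contains $\partial\Theta$ with finite index. If $n$ is odd, then $L_{n+2}$ is finite, hence so are $\Theta$ and $Z$. Assume from now on that $n=2k$.

For $g\in\ker w-\{1\}$, let $\rho_g(f)$ be the Atiyah–Singer invariant of the mapping torus of $\tilde f$. That is, if $m$ copies of this torus bound an oriented manifold with free $\langle g\rangle$-action, then $m\rho_g(f)$ is the $g$-signature of that manifold. The vector $\rho=(\rho_g)$ depends only on the class of $f$ in $\bar\Gamma$.

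Let $U$ be the group of $\pi$-linear isometries of $H$, and let $\Sigma$ be a pair of pants. For $u_1,u_2\in U$, let $\mu_g(u_1,u_2)$ be the $g$-signature of $H^1(\Sigma,\partial\Sigma;H)$, where the monodromies are $u_1,u_2$. This is Meyer's cocycle [Me, A], summed over the eigenspaces of $g$ with their eigenvalues as weights. It is bounded, and it vanishes if either argument is $1$.

For a bundle over $\Sigma$, the Serre spectral sequence relative to the boundary has only the columns 1 and 2. Column 2 lies in the radical of the cup product form. So, with suitable orientations,
$$\rho(f_1)+\rho(f_2)-\rho(f_1f_2)=\mu(\Phi f_1,\Phi f_2).\tag{1}$$
In particular $\rho$ is a quasimorphism. Its restriction to the group acting trivially on $H$ is a homomorphism invariant under conjugation.

Let $y\in L_{n+2}$ give the diffeomorphism $f$. Take the normal cobordism on $M\times I$ realizing $y$, and identify the two ends of $M\times I$ throughout. This gives a cobordism from $M\times S^1$ to $T_f$ whose cover has $g$-signatures $s(y)$. Hence $\rho(f)=\pm s(y)$.

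The kernel of $s$ has finite image in $\bar P$, and $s(L_{n+2})$ has rank $r$. By Proposition 8, $\rho\partial$ therefore has finite kernel on $\Theta$ and image of rank $r$. So **$\rho|Z$ has finite kernel, and its image is free abelian of rank $r$.** ∎

*Proof of Theorem 5.* **(2) implies (1).** Suppose $\mu$ is a coboundary on $\Delta$. By equation (1), $\rho|Z$ extends to a homomorphism from $\Pi$ to a vector space. The image is finitely generated, so we can project it to $\mathbb Z^r$ injectively on $\rho(Z)$. Together with $\Phi$, this gives a map $\Pi\to\Delta\times\mathbb Z^r$ with finite kernel and image of finite index.

**(1) implies (2).** There are a subgroup $\Pi_1\subset\Pi$ of finite index and a surjection $q:\Pi_1\to\Delta'$ with finite kernel, where $\Delta'$ is a torsion-free arithmetic group. Indeed, the existence of such data is preserved by each step of a commensurability. We may take $\Delta'$ Zariski dense in a connected group $E'$, with Lie algebra $\mathfrak e=\mathfrak l\ltimes\mathfrak u$, where $\mathfrak l$ is a reductive Levi factor and $\mathfrak u$ belongs to the unipotent radical.

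The commutator $[\Pi,Z]$ lies in the finite group $\ker(\rho|Z)$. So $q(Z\cap\Pi_1)$ is central in $E'$.

Suppose $z\in Z\cap\Pi_1$ vanishes in $H_1(\Pi_1;\mathbb Q)$. The radical of $[E',E']$ is unipotent. So a power of $q(z)$ is $\exp\xi$, with $\xi$ a central element of
$$\mathfrak u\cap[\mathfrak e,\mathfrak e]=[\mathfrak l,\mathfrak u]+[\mathfrak u,\mathfrak u].$$
Since $\mathfrak l$ acts semisimply and kills $\xi$, we get $\xi\in[\mathfrak u,\mathfrak u]$. A further power of $q(z)$ thus lies in the commutator subgroup of the nilpotent group $\Delta'\cap\exp\mathfrak u$.

The preimage of this nilpotent group in $\Pi_1$ is amenable. On it, the homogenization $\lim\rho(f^m)/m$ is therefore a homomorphism. The homogenization agrees with $\rho$ on $Z$, so $\rho(z)=0$.

It follows that $\rho|Z\cap\Pi_1$ extends to a homomorphism $h$ on $\Pi_1$. By equation (1), $\rho-h$ descends to $\Phi(\Pi_1)$ and bounds $\mu$ there. By transfer, $\mu$ is a coboundary on $\Delta$.

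**(2) is equivalent to (3).** We may pass to subgroups of finite index. For a connected Lie group, a homomorphism $\chi:\pi_1\to\mathbb C$ defines a class in $H^2(-;\mathbb C)$ of every abstract subgroup, by pushing out the universal covering extension.

Split each eigenspace of $g$ into positive and negative parts $H_\lambda^\pm$ under a maximal compact subgroup of $U$. By the signature formula for flat Hermitian bundles over surfaces [A, §2], $[\mu_g]$ is the class of a nonzero constant multiple of
$$\chi_g=\sum_\lambda\lambda\,\big(\deg\det H_\lambda^+-\deg\det H_\lambda^-\big).$$
On a circle generated by $\xi$ in a compact subgroup, this is a fixed nonzero multiple of $\operatorname{tr}(gJ\xi)$. Circles generate $\pi_1K$, and their generators span $\operatorname{Lie}K$. For $w(g)=-1$, conjugation by $J$ shows that the trace is zero. Hence $(*)$ says exactly that every $\chi_g$ vanishes on $\pi_1S(\mathbb R)$. In particular $(*)$ is independent of choices.

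The identity component of the group $E\supset\Delta$ maps onto a product of a torus and $\mathbb Q$-simple groups $S_i$, with unipotent-by-finite kernel. This is a rational isomorphism on fundamental groups of real points, so $[\mu_g]$ is a sum of classes pulled back from the factors. The torus contributes zero, since its universal cover is abelian.

By the Levi decomposition, $\Delta$ virtually contains an arithmetic subgroup $\Delta_i$ of each $S_i$. So $[\mu_g]$ vanishes if and only if it vanishes on each $\Delta_i$. By Proposition 7, the $S_i$ with noncompact real points are, up to isogeny, the corresponding Levi factors of $G_M$. Compact factors have finite fundamental group and play no role. If $S_i$ is isogenous over $\mathbb Q$ to $SL_2$, then $\Delta_i$ is virtually free and the class vanishes.

For any other $S_i$, we claim that a nonzero $\chi:\pi_1S_i(\mathbb R)\to\mathbb R$ gives a nonzero class on $\Delta_i$. This class is the restriction of a nonzero combination of Kähler classes. These are continuous and bounded, and restriction to a lattice is injective in bounded cohomology.

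If the real rank is at least 2, then $\Delta_i$ is an irreducible lattice in the product of the noncompact factors. For such lattices $H^2_b(\Delta_i;\mathbb R)\to H^2(\Delta_i;\mathbb R)$ is injective [BM, Theorem 21], and the claim follows.

In real rank 1, the symmetric space is a complex ball, and the class is a multiple of the Kähler class of the quotient. It is nonzero if the quotient contains a compact complex curve. This holds if the quotient is compact. It also holds in complex dimension at least 2, because the Baily–Borel compactification [BB] is projective and adds only finitely many points. In the remaining case $S_i$ is $\mathbb Q$-isotropic, so it has no compact real factor. It is then isogenous to $SL_2$ over $\mathbb Q$, which was excluded. ∎

## Examples

Suppose the image of $G_M$ in $GL(H)$ contains a connected semisimple $\mathbb Q$-subgroup $S_0$ with no factor isogenous over $\mathbb Q$ to $SL_2$. By the Levi–Malcev theorem, $S_0$ lifts up to isogeny into a conjugate of $S$. So $(*)$ fails as soon as one of the traces $\operatorname{tr}(gJ\xi)$ is nonzero on a compact subgroup of $S_0(\mathbb R)$.

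*Proof of Theorem 2.* The case $r=0$ follows from Theorem 4. Let $g$ be active, put $\varepsilon=(-1)^k$, and consider $M\,\#\,3(S^k\times S^k)$.

The new summands contribute to $H$ the basis $xa_i,xb_i$, with $x\in\pi$ and $1\le i\le3$. Here $\langle xa_i,xb_i\rangle=w(x)$, and other pairs of distinct basis elements pair to zero, apart from the transposed ones. Take this basis to be orthonormal, and orthogonal to $H_k(\tilde M;\mathbb R)$.

For $h\in\pi$, join the three summands by arcs, changing the arc to the first summand by $h$. This gives an embedded punctured $\#3(S^k\times S^k)$, one of whose lifts has homology basis
$$ha_1,\ hb_1,\ a_2,\ b_2,\ a_3,\ b_3 .$$
Diffeomorphisms supported there realize a subgroup of finite index in the isometry group of this lattice [Kr]. So the image of the algebraic group contains a copy $S_h$ of $Sp_6$ or $SO_{3,3}$.

Let $S_0$ be generated by all the $S_h$. Its Lie algebra is perfect and stable under transposition, so $S_0$ is semisimple. It has no quotient $PGL_2$, since the $S_h$ have none.

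Put
$$\eta_{u,v}(z)=\sum_{x\in\pi}w(x)\big(\langle xv,z\rangle\,xu-\varepsilon\langle xu,z\rangle\,xv\big).$$
For $u,v$ in the span of the six classes above, $\eta_{u,v}$ lies in $\operatorname{Lie}S_h$. Therefore
$$\eta=\eta_{ga_1,a_1}=[\eta_{ga_1,a_2},\,\eta_{b_2,a_1}]\in\operatorname{Lie}S_0 .$$
The element $\xi=\eta-\eta^T=\eta+J\eta J^{-1}$ belongs to the Lie algebra of the compact group $S_0(\mathbb R)\cap O(H)$. Since $g$ commutes with $J$,
$$\tfrac12\operatorname{tr}(gJ\xi)=\operatorname{tr}(gJ\eta)=\sum_{x:\ gxg=x}w(x)-\varepsilon\sum_{x:\ gx=xg}w(x).$$
Because $g$ is active, $w(x)=-\varepsilon$ in the first sum and $w(x)=1$ in the second. The second sum is nonempty, so the trace is nonzero. Theorem 1 now applies. ∎

*Proof of Theorem 3.* Write $\pi=\{1,t\}$. In both examples $H^3(\tilde M)$ will have a $t$-invariant part of dimension 4. We first show that its group $Sp_4$, acting trivially on the anti-invariant part, lies in the image of $G_M$.

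For $M=(\mathbb RP^3\times S^3)\,\#\,(S^3\times S^3)$, the cover is $\#3(S^3\times S^3)$. The $(+1)$- and $(-1)$-eigenspaces of $t$ in degree 3 have dimensions 4 and 2. Killing the generators of degree greater than 3 gives an equivariant quasi-isomorphism from the minimal model to the cohomology ring. So equivariant ring automorphisms lift to the model. The rational Pontryagin classes vanish, and the assertion follows.

For the second example, attach a trivial 2-handle to $\mathbb RP^3\times D^4$, creating a sphere $\iota$. Then attach a 3-handle along $(1-t)\iota$. Call the result $N$, and let $M=\partial N$. We have $\tilde N\simeq S^2\vee S^3\vee S^3$, and $t$ acts trivially on its homology.

By duality, $\tilde M$ has torsion-free homology with Betti numbers $1,0,1,4,1,0,1$. The involution acts unipotently on this homology, and hence trivially. So $M$ is nilpotent, and $t$ acts trivially on the minimal model.

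Since $H^4(\tilde N)=0$, both $p_1$ and the square of $H^2(\tilde M)$ vanish. Thus $Sp_4$ acts on the cohomology ring, fixing the fundamental class and $p_1$. Simply connected 6-manifolds are formal [NM], so the assertion follows again.

In either case, let $\xi$ be $J$ on the invariant part and zero on its complement. Then $\operatorname{tr}(tJ\xi)=-4$. So $\chi_t$ is nonzero on $\pi_1Sp_4(\mathbb R)=\mathbb Z$.

The group $\Delta$ contains a corresponding subgroup $\Delta_1$ of finite index in $Sp_4(\mathbb Z)$. Here $r=1$. Modulo the finite group $\ker(\rho|Z)$, the group $\Phi^{-1}(\Delta_1)$ is a central extension of $\Delta_1$ by $\mathbb Z$. By equation (1), its rational class is a nonzero multiple of the class of the universal cover of $Sp_4(\mathbb R)$.

The two extensions become isomorphic after pushing out along suitable nonzero maps $\mathbb Z\to\mathbb Z$. So $\Phi^{-1}(\Delta_1)$ is commensurable to the preimage of $Sp_4(\mathbb Z)$ in that universal cover. By Deligne's theorem [De], the subgroups of finite index in this preimage have infinite intersection.

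This last property passes to overgroups. It is also invariant under commensurability, because a quotient of a residually finite group by a finite normal subgroup is residually finite. So $\Pi$ is not commensurable to a residually finite group. ∎

## Acknowledgments

Several ideas above are borrowed. The combination of minimal models with surgery is due to Sullivan [S], and its equivariant form to Triantafillou [T1, T2]. The treatment of torsion in Proposition 7 follows [BKK]. The last step of Proposition 6 is a case of a lemma proved in [Ku].

Chang and Weinberger [CW] observed that torsion in the fundamental group forces an infinite mapping class group in dimensions $4m+2$. Krannich and Randal-Williams [KR] brought Deligne's extension into the subject, with a finite kernel coming from exotic spheres.

The class $\kappa$ is suggested by parametrized fixed point theory [GN] and by the index theorem of [DWW]. The family in Lemma 11 is a variant of the realization construction of [HW, I].
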